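# Solving SDD Linear Systems with Linear Work and Polylogarithmic Depth

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve $n\times n$ symmetric diagonally dominant (SDD) systems with $m$ nonzeros to accuracy $\epsilon$ in expected work $O(m\log(1/\epsilon))$ and expected depth $O(\log^{2+\delta}n\,\log(1/\epsilon))$, for any fixed $\delta>0$. The bounds include all preprocessing and do not depend on the condition number. The best previous bound, even for sequential algorithms, was $O(m(\log\log n)^{O(1)}\log(1/\epsilon))$.

## 1. Introduction

### Previous results

Spielman and Teng [ST14] gave the first nearly-linear-time SDD solver. Peng and Spielman [PS14] gave the first with nearly-linear work and polylogarithmic depth. The table lists total costs for constant $\epsilon$, where $\kappa$ is the condition number. General $\epsilon$ costs a further factor $O(\log(1/\epsilon))$.

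| Algorithm | Work | Depth |
|---|---|---|
| Peng–Spielman [PS14] | $m\log^{O(1)}n\,\log^3\kappa$ | $\log^{O(1)}n\,\log\kappa$ |
| Sachdeva–Zhao [SZ23] | $m\log^3n\log\log n$, or $(m+n\log^5n)\log n\log\log n$ | $\log^2n\log\log n$ |
| Cohen et al. [CKM+14] | $m\sqrt{\log n}\,(\log\log n)^{O(1)}$ | sequential |
| Jambulapati–Sidford [JS25] | $m(\log\log n)^{O(1)}$ | sequential |
| **This paper** | $m$ | $\log^{2+\delta}n$ |

Lee, Peng and Spielman [LPS15, KLPSS16] showed that there are approximate inverses that can be *applied* in linear work, but their constructions take superlinear work. Linear sequential time was known when $m\ge n\log^{c}n$ for a suitable constant $c$ [KLP16]. The recent parallel sparsifier of Baumann and Zöcklein [BZ26] also has superlinear work.

### The new result

**Theorem 1.** Fix $\delta\in(0,1]$. There is a randomized algorithm that takes an $n\times n$ SDD matrix $M$ with $m\ge n$ nonzeros, a vector $b$ in the range of $M$, and $\epsilon\in(0,1/2]$, and returns $x$ with
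$$\mathbb E\,\|x-M^+b\|_M^2\le\epsilon^2\,\|M^+b\|_M^2 .$$
Its expected work is $O(m\log(1/\epsilon))$ and its expected depth is $O(\log^{2+\delta}n\,\log(1/\epsilon))$.

For constant $\epsilon$ the work is optimal. The error guarantee has the same form as in [JS25]. The depth exceeds that of [SZ23] by less than a factor $\log^\delta n$.

We use a CRCW PRAM with unit-cost exact real arithmetic and comparisons, in which an exponential random variable can be drawn at unit cost. We make no claim about bit complexity, and the constants are far too large for practical use.

### Ideas and credit

The algorithm alternately reduces the number of vertices and the number of edges. The vertex reduction (Section 5) is a variant of the sparsified elimination of [LPS15, KLPSS16].

The edge reduction samples edges by stretch [KMP14] without logarithmic oversampling, as in [CKM+14, JS25]. Two obstacles have kept this approach from running in linear time.

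1. *It needs a sparse graph through which the edges have small total stretch.* We allow this graph to contain new edges, and require the input to dominate its Laplacian only in expectation. Section 3 builds such a graph in linear work. The construction uses the clustering rule of Baswana and Sen [BS07] and a deferred-sampling argument in the style of Karger, Klein and Tarjan [KKT95].

2. *The sample is not a spectral approximation.* A small error in the recursive solution may therefore be a large error in the input graph. In Section 4 we keep only certain local potential differences of the recursive solution, whose errors we can control. We fix these differences, contract, and solve again with a fresh and eventually much smaller sample. The resulting decomposition resembles a hierarchical basis [Yse86].

## 2. Preliminaries

Logarithms are base 2, and $C$ denotes absolute constants that may change from line to line. Graphs have positive weights $w_e$ and may have parallel edges. Orient each edge $e=uv$ arbitrarily and put
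$$\Delta_ex=x_u-x_v,\qquad L(x)=\sum_e w_e(\Delta_ex)^2.$$
For a quadratic form $Z$, we write $Z(x,y)$ for its bilinear form. For $\phi\in\mathbb R^E$ and a walk $W$, let $\phi(W)$ be the signed sum of $\phi$ along $W$.

An *instance* is a connected graph together with a vector $b\perp\mathbf 1$. Let $x^*=L^+b$ and
$$Q(x)=2\langle b,x\rangle-L(x),\qquad \mathrm{opt}=\max Q=L(x^*).$$
Then $\mathrm{opt}-Q(x)=L(x-x^*)$.

An algorithm has *progress* $\rho$ if its output satisfies $\mathbb E\,Q(x)\ge\rho\cdot\mathrm{opt}$ for every $b$. Running it $k$ times on successive residuals, with fresh randomness, gives
$$\mathbb E\,L(x-x^*)\le(1-\rho)^k\,\mathrm{opt}.\tag{1}$$
A *weak solver* is an algorithm with progress $1/3$.

We use the following published results.

- **Parallel primitives.** The following take expected linear work and logarithmic depth: prefix sums and tree sums [JaJ92], grouping by key [GSSB15], lowest common ancestors [SV88], and connected components [Gaz91].
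- **Alias tables** [HS19]. A distribution on $N$ items can be written as the average of $N$ distributions, each supported on at most two items, in $O(N)$ work and $O(\log N)$ depth.
- **Expanders** [HLW06, Theorem 8.2]. For every $s$, the Margulis–Gabber–Galil graph on $\mathbb Z_s^2$ is 8-regular, and its nontrivial eigenvalues have absolute value at most $5\sqrt2$.
- **Matrix Chernoff** [Tro12]. If independent $d\times d$ matrices satisfy $0\preceq X_k\preceq I/\alpha$ and $\sum_k\mathbb EX_k=I$, then $\Pr[\lambda_{\min}(\sum_k X_k)<1/2]\le de^{-\alpha/8}$.
- **Base solver** [SZ23, Theorem 1.1]. A Laplacian system can be solved to constant relative error, with high probability, in $O(m\log^3n\log\log n)$ work and $O(\log^2n\log\log n)$ depth. We need this only for the depth bound.

## 3. Routing through a sparse random graph

Set $p=1/30$, $q=10^{-6}$ and $\Gamma_j=(16/q)\,60^j$.

**Lemma 2.** Let $G$ be a loopless graph with $m$ edges and at most $n$ vertices. In expected work $O(m+n)$ and depth $O(\log^2(m+n))$ one can compute:

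- a rooted forest on $V(G)$, not necessarily a subgraph of $G$;
- for each forest edge $g$, a level $j(g)\ge0$, with levels strictly increasing towards the root;
- for each forest edge $g$, an implicitly represented walk $W_g$ in $G$ joining its ends;
- a set of *accepted* edges of $G$, each with both ends in one tree.

Let $\ell_g$ be the total weight of accepted edges whose forest path contains $g$. Then:

(a) the expected number of accepted edges is at least $qm/2-Cn$;

(b) $\mathbb E\sum_g\Gamma_{j(g)}^3\le Cn$;

(c) for every fixed $\phi\in\mathbb R^E$, we have $\mathbb E\sum_g(\ell_g/\Gamma_{j(g)})\,\phi(W_g)^2\le8\sum_ew_e\phi_e^2$.

*Proof.* **Construction.** Give each edge an independent rank with $\Pr[\text{rank}\ge j]=p^j$. An edge is *visible at level $j$* if its rank is at least $j$.

At level $j$ we have a vertex set $V_j$ and a set of *live* edges. Each live edge has two distinct current ends in $V_j$ and a walk in $G$ between them. At level 0 all vertices are present and all edges are live. Until $V_j$ is empty, do the following.

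1. Each vertex of $V_j$ independently becomes a *centre* with probability $q$. The centres form $V_{j+1}$. Put $\pi(v)=v$ for each centre $v$.

2. Each non-centre $u$ gives every live edge $e$ at $u$ an independent exponential clock of rate $w_e$. It *scans* these edges in clock order.
   - An invisible edge is passed over.
   - At a visible edge to a non-centre $v$, it *rejects* all live edges between $u$ and $v$ and continues.
   - At a visible edge to a centre $v$, it stops and sets $\pi(u)=v$. This creates a forest edge $g=uv$ of level $j$, whose walk is that of the scanned edge. Let $c_g>0$ be the total weight of the visible live edges at $u$ that $u$ did not reject.

   A non-centre that never stops becomes a root.

3. A live edge $uv$ that was not rejected is *captured* if $\pi(u)=\pi(v)$. An edge that was not scanned, rejected or captured stays live. Its new ends are $\pi(u),\pi(v)$, and its walk is extended by the walks of the new forest edges at $u$ and $v$. These ends are defined because a root scans all its edges.

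Finally, let $N_g$ be the sum of the unweighted $G$-degrees of the vertices below $g$. Accept $e$ if its ends lie in one tree and
$$w_e\sum_{g\in\text{path of }e}\frac{N_g}{\Gamma_{j(g)}c_g}\le1.\tag{2}$$
At most $N_g$ paths use $g$, so we always have $\ell_g\le\Gamma_{j(g)}c_g$.

**Cost, and (b).** The forest and the numbers $c_g$ depend only on visible edges. The algorithm therefore processes only these; invisible edges are followed only in the analysis. Level $j$ takes expected work $O(mp^j+nq^j)$, and the expected number of levels is $O(\log 2n)$. Test (2) and the loads $\ell_g$ are computed with tree sums and lowest common ancestors. Part (b) holds because $\mathbb E|V_j|\le nq^j$ and $60^3q<1$.

**Proof of (c).** Condition on the earlier levels and on which edges are visible at level $j$. Fix a non-centre $u$. For each vertex $v$ joined to $u$ by visible live edges, let $a_v$ be their total weight and $\tau_v$ their smallest clock at $u$. For $z\ne v$,
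$$a_z\Pr[\pi(u)=v,\ \tau_v<\tau_z]=a_v\Pr[\pi(u)=z,\ \tau_z<\tau_v].$$
Indeed, both sides equal $q\,a_va_z\,\mathbb E\int_0^{\tau}e^{-(a_v+a_z)s}\,ds$, where $\tau$ is the minimum of $\tau_y$ over centres $y\notin\{v,z\}$.

When $\pi(u)=v$, the new forest edge has $c_g=a_v+\sum_{z:\tau_z>\tau_v}a_z$. Summing the identity over $z$ gives
$$\mathbb E\,[c_g\mathbf 1_{\pi(u)=v}]\le2a_v.$$
The edge attaining $\tau_v$ is $e$ with probability $w_e/a_v$, independently of all the values $\tau_z$. Hence $\mathbb E\,[c_g\mathbf 1_{u\text{ stops at }e}]\le2w_e$.

Let $\mathcal E_j$ be the sum of $w_e\,\phi(\text{walk of }e)^2$ over the visible live edges at level $j$. Let $\mathcal T_j=\sum_{j(g)=j}c_g\phi(W_g)^2$. Each edge has two ends, so $\mathbb E\mathcal T_j\le4\,\mathbb E\mathcal E_j$.

A visible edge that stays live is counted in $c_g$ at each of its non-centre ends. It is visible at level $j+1$ with probability $p$, independently of levels $0,\dots,j$. Using $(x+y+z)^2\le3(x^2+y^2+z^2)$,
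$$\mathbb E\mathcal E_{j+1}\le3p\,(\mathbb E\mathcal E_j+\mathbb E\mathcal T_j)\le\tfrac12\mathbb E\mathcal E_j.$$
Thus $\sum_j\mathbb E\mathcal T_j\le8\mathcal E_0$. Since $\ell_g/\Gamma_{j(g)}\le c_g$, part (c) follows.

**Proof of (a).** The *transcript* of a level consists of its centres, its clocks, and the ranks of its scanned edges. The transcripts determine the live edges and the forest, though not the numbers $c_g$. Given the transcripts so far, the ranks of edges that have never been scanned remain independent, with their original law.

Call a scan of $e$ by $u$ *early* if $u$ had not already rejected $e$. Call an edge *exceptional* if it ever has an early scan.

Condition on the transcripts before level $j$, and expose the scan of a single non-centre $u$. Each early scan reveals a new rank. If the edge is visible, it also reveals a centre choice that $u$ has not yet examined. So each early scan stops $u$ with probability $qp^j$. The expected number of exceptional edges is therefore at most
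$$\sum_j \frac{nq^j}{qp^j}=O(n).$$

Next fix a live edge $uv$. The event that $u$ is a non-centre whose scan reaches a visible edge to $v$ is independent of whether $v$ is a centre. On this event, the edge is captured if $v$ is a centre and is rejected by $u$ otherwise. The events $\pi(u)=v$ and $\pi(v)=u$ are disjoint. Summing over both ends and all levels gives
$$\Pr[e\text{ rejected}]\le\frac{1-q}q\Pr[e\text{ captured}].$$
Every edge is eventually rejected, captured or exceptional. Hence
$$\Pr[e\text{ captured}]\ge q\,(1-\Pr[e\text{ exceptional}]).$$
Call $e$ *good* if it is captured and not exceptional. The expected number of good edges is at least $qm-O(n)$.

It remains to count good edges that fail (2). For a forest edge $g$ created by $u$ at level $j$, let $K_g$ be the set of live edges at $u$ that neither end scanned or rejected. A good edge is never scanned or rejected, so it lies in $K_g$ for every $g$ on its forest path.

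Condition on the transcripts through level $j$. The visibility indicators $\xi_e$ of the edges in $K_g$ are independent with mean $p^j$. Put $D=\sum_{e\in K_g}\xi_ew_e\le c_g$ and $D_e=D-\xi_ew_e$. With the convention $0/0=0$,
$$\mathbb E\sum_{e\in K_g}\min\Big(1,\frac{w_e}{c_g}\Big)\le\mathbb E\sum_{e\in K_g}\frac{2w_e}{w_e+D_e}=2p^{-j}\,\mathbb E\sum_{e\in K_g}\frac{\xi_ew_e}{D}\le2p^{-j}.$$

A good edge that fails (2) satisfies
$$\sum_{g\in\text{path of }e}\Big(1+\frac{N_g}{\Gamma_{j(g)}}\Big)\min\Big(1,\frac{w_e}{c_g}\Big)\ge1.$$
The numbers $N_g$ at level $j$ are determined by the transcripts through level $j$, and they sum to at most $2m$. So the expected number of good edges failing (2) is at most
$$\sum_j2p^{-j}\big(nq^j+2m/\Gamma_j\big)=O(n)+qm/2.\qquad\square$$

Repeating Lemma 2 routes every edge.

**Lemma 3.** Let $G$ have at most $m$ edges and at most $n$ vertices, with loops allowed, and put $r=\log(2+m/n)$. In expected work $O(m+n)$ and depth $O(r\log^2(m+n))$ one can compute a graph $S$ on $V(G)$ with the following data:

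- each edge $e$ of $G$ has a path $P(e)$ in $S$ joining its ends;
- each edge $g$ of $S$ has a number $\mu_g\ge1$ and a walk $W_g$ in $G$ joining its ends.

With $\ell_g=\sum_{e:\,g\in P(e)}w_e>0$, the following hold.

(a) Always, $\sum_g\mu_g^3\le Cnr^4$.

(b) For every fixed $\phi$, we have $\mathbb E\sum_g(\ell_g/\mu_g)\phi(W_g)^2\le\sum_ew_e\phi_e^2$.

(c) Within the same work and depth bounds, one can compute all $\phi(W_g)$ from $\phi$, and all path sums $\sum_{g\in P(e)}\omega(g)$ from numbers $\omega(g)$.

(d) For any $e$ and $\mu\ge1$, the edges $g\in P(e)$ with $\mu_g\le\mu$ can be listed in time $O(\log2\mu)$.

*Proof.* Loops get empty paths. While the number $m'$ of unrouted edges exceeds a large constant times $n$, run Lemma 2 on them. Call the run successful if it accepts at least $qm'/8$ edges and $\sum_g\Gamma_{j(g)}^3\le16Cn/q$.

The expected number accepted is at least $qm'/4$, so the first condition has probability at least $q/8$. The second fails with probability at most $q/16$. Thus a run succeeds with probability at least $q/16$. Discard unsuccessful runs. After a successful run, add its forest to $S$ and route its accepted edges in that forest.

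There are at most $R=O(r)$ successful runs, and $m'$ decreases geometrically. This gives the cost bounds. Each of the remaining $O(n)$ edges is added to $S$ and routed through itself. Unused edges of $S$ are deleted.

Put $\sigma=1+128R/q$. Let $\mu_g=\sigma\Gamma_{j(g)}$ for forest edges and $\mu_g=\sigma$ for the others. Part (a) is immediate. Conditioning on success multiplies the bound in Lemma 2(c) by at most $16/q$, which gives (b).

For (c), replay the concatenations of walks, and use tree sums. For (d), climb from both ends of $e$ towards their lowest common ancestor. The numbers $\mu_g$ grow by a factor of at least 60 per step. $\square$

## 4. Reducing the number of edges

**Proposition 4.** Consider instances with at most $n$ vertices and at most $m$ edges, where $n\ge2$. Put $r=\log(2+m/n)$ and $I=\lceil\sqrt{\log\log2n}\,\rceil$. There is a weak solver that, for each $i=1,\dots,I$, makes $O(i^7)$ calls to an arbitrary weak solver on instances with at most $C2^{-i}nr^4$ edges. Apart from these calls, its expected work is $O(m+n)$ and its expected depth is $O\big((r+I^{O(1)})\log^2(m+n)\big)$.

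### 4.1 Clusters and links

We maintain a partition of $V$ into *clusters*. Let $U\subseteq\mathbb R^V$ be the space of vectors that are constant on clusters.

We also maintain a set of *links*. A link $f$ joins two clusters $X,X'$, possibly equal. It carries a *multiplier* $\lambda_f\ge1$ and a linear functional $f(\cdot)$ on all of $\mathbb R^V$, such that $f(x)=x(X)-x(X')$ for $x\in U$.

Each input edge $e$ has a *route*: a walk of links joining the clusters of its ends. The *load* $\ell_f>0$ is the total weight of the routes through $f$, counted with multiplicity. Define
$$c_f=\ell_f/\lambda_f,\qquad H(x)=\sum_fc_f\,f(x)^2,\qquad \operatorname{len}(e)=\sum_{f\in\text{route of }e}1/c_f .$$

The links connect all clusters, because the input graph is connected. Cauchy–Schwarz along a simple path inside the route of $e$ gives the first relation below, and exchanging sums gives the second:
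$$(\Delta_ex)^2\le\operatorname{len}(e)\,H(x)\quad(x\in U),\qquad\sum_ew_e\operatorname{len}(e)=\sum_f\lambda_f.\tag{3}$$

Initially the clusters are singletons and the links are the input edges, with multiplier 1. Thus initially $H=L$.

Given a threshold $\Lambda$, call a link *light* if $\lambda_f\le\Lambda$, and *heavy* otherwise. We use two operations.

**Reroute$(\Lambda)$.** Apply Lemma 3 to the graph of light links, weighted by their loads. Replace these links by the edges $g$ of $S$. Set $\lambda_g=\Lambda\mu_g$, and let $g(\cdot)$ be the signed sum of the old functionals along $W_g$. In every route, replace each light link $f$ by $P(f)$. Heavy links are kept, and for them we put $P(f)=f$.

Lemma 3(b) with $\phi_f=f(x)$, together with $\ell_f\le\Lambda c_f$ for light links, gives
$$\mathbb E\,H_{\rm new}(x)\le H(x)\qquad\text{for every fixed }x\in\mathbb R^V.\tag{4}$$

**Merge$(\Lambda)$.** A cluster is *frozen* if it meets a heavy link. We use this operation only when there are $k\ge2$ clusters, at most half of them frozen. It is a randomized Borůvka step.

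Every cluster flips a fair coin. Every unfrozen cluster $X$ picks an incident non-loop link with probability proportional to its load. Let $\pi(X)$ be the other end of this link. The cluster $X$ *moves* if it flipped tails and $\pi(X)$ flipped heads. Repeat this experiment until at least $k/16$ clusters move, and then merge each moving $X$ into $\pi(X)$. At least $k/8$ clusters move in expectation, so each trial succeeds with probability at least $1/16$.

Define a linear map $F:U\to U$ by $(Fx)(X)=x(X)-x(\pi(X))$ if $X$ moves, and $(Fx)(X)=0$ otherwise. Then $x-Fx\in U_{\rm new}$. We claim that
$$\mathbb E\,(L+H)(Fx)\le32\Lambda\,H(x)\qquad\text{for every fixed }x\in U.\tag{5}$$

Let $d(X)$ be the total load of the non-loop links at $X$. The route of every input edge leaving $X$ uses such a link, and $c_f\le\ell_f$. Therefore
$$(L+H)(Fx)\le4\sum_Xd(X)\,(Fx)(X)^2.$$
In one trial the last sum has expectation at most
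$$\frac14\sum_{X\text{ unfrozen}}\ \sum_{f\text{ at }X}\ell_ff(x)^2\le\frac\Lambda2H(x).$$
Conditioning on success costs a factor of at most 16. This proves (5).

### 4.2 The schedule

Let $\Lambda_i=2^{i^2}$, $Y_1=Cnr^4$ and $Y_{i+1}=Ci^8Y_i$, with $C$ large. Put $n_i=4Y_i/\Lambda_i^3$.

- Round 0 consists of Reroute$(1)$.
- Round $i$, for $1\le i<I$, consists of exactly $33i^2$ *steps*, followed by Reroute$(\Lambda_i)$. A step performs Merge$(\Lambda_i)$ if there are more than $\max(1,n_i)$ clusters. Otherwise it changes nothing, and we put $F=0$.
- Round $I$ consists of one final step, with no merge.

Number the steps $t=1,\dots,T$. The round $i$ containing step $t$ is deterministic, and $t=O(i^3)$. Let $S_i$ be the set of links during round $i$. We claim that, for $i\ge1$, we always have
$$\lambda_f\ge\Lambda_{i-1}\quad(f\in S_i),\qquad\sum_{f\in S_i}\lambda_f^3\le Y_i.\tag{6}$$

For $i=1$ this is Lemma 3(a). Assume it for $i$. At most $2Y_i/\Lambda_i^3=n_i/2$ clusters are frozen, so Merge is applicable whenever it is called.

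The round starts with at most $|S_i|+1\le2Y_i$ clusters. Since $(15/16)^{33i^2}\le\Lambda_i^{-3}$, it ends with at most $\max(1,n_i)$. If one cluster remains, rerouting creates no links. Otherwise Lemma 3 applies with at most $n_i$ vertices and at most $Y_i$ edges, so its logarithmic parameter is $O(i^2)$. The new links then satisfy
$$\sum_g\lambda_g^3=O(\Lambda_i^3n_ii^8)=O(i^8Y_i).$$
Both the new and the retained links have multipliers at least $\Lambda_i$. This proves (6).

Put $s_i=Y_i/\Lambda_{i-1}^2$. We have $\Lambda_i/\Lambda_{i-1}^2=2^{-i^2+4i-2}$ and $Y_i\le Y_12^{O(i\log2i)}$. Hence, for every constant $a$,
$$|S_i|\le\sum_{f\in S_i}\lambda_f\le s_i,\qquad 2^{a\,i\log2i}\,\Lambda_is_i=O(2^{-i}Y_1).\tag{7}$$
Also $n_i\le4s_i$ and $Y_1=O(m+n)$. So the whole schedule takes expected work $O(m+n)$. It does not depend on $b$.

### 4.3 The solver

Let $U_t$ and $H_t$ be the space and the form at the start of step $t$, and put $L_t=L+H_t$. Let $F_t$ be the map of step $t$, and let $\operatorname{len}_i$ denote lengths during round $i$. For a step $t$ in round $i$, set
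$$\alpha_t=10^5\Lambda_it^2,\qquad\epsilon_t=(770\Lambda_i)^{-t}/\alpha_t.$$

We maintain an offset $o_t\in\mathbb R^V$, starting from $o_1=0$. Step $t$ proceeds as follows.

1. Draw independent variables $\nu_{e,t}\sim\operatorname{Poisson}(\alpha_tw_e\operatorname{len}_i(e))$. If $\sum_e\nu_{e,t}>100t^2\alpha_ts_i$, abort and return 0. Otherwise put
$$Z_t(x)=H_t(x)+\sum_{e:\,\operatorname{len}_i(e)>0}\frac{\nu_{e,t}}{\alpha_t\operatorname{len}_i(e)}(\Delta_ex)^2.$$

2. Let $z_t$ maximize $2\langle b,x\rangle-Z_t(x)$ over $o_t+U_t$. Finding $z_t-o_t$ is an instance on the graph of clusters, whose edges are the links and the sampled edges. Use (1) and $O(\log(1/\epsilon_t))=O(i^5)$ weak solves to compute $y_t\in o_t+U_t$ with
$$\mathbb E\,Z_t(y_t-z_t)\le\epsilon_t\,Z_t(z_t-o_t),$$
where the expectation is over these solves.

3. If $t<T$, put $o_{t+1}=o_t+F_t(y_t-o_t)$. If $t=T$, return $y_T$ when $Q(y_T)\ge0$, and return 0 otherwise.

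Round $i$ makes $O(i^7)$ calls. By (7), each has $O(2^{-i}Y_1)$ edges, as claimed in Proposition 4. By (3), (7) and Markov's inequality, the probability of aborting is at most $\sum_t1/(100t^2)<0.02$.

### 4.4 Correctness

We analyse the process that never aborts and solves any oversized instance exactly. We account for aborts at the end. Randomness is exposed in time order: the samples of step $t$, its weak solves, its merge, and then any rerouting.

Let $x_t$ maximize
$$\Phi_t(x)=2\langle b,x\rangle-L_t(x)$$
over $o_t+U_t$, and put $v_t=\Phi_t(x_t)$. Since $\Phi_t\le Q$, we have $v_t\le\mathrm{opt}$. For $y\in o_t+U_t$,
$$\Phi_t(y)=v_t-L_t(y-x_t).\tag{8}$$

Put $a_t=\mathbb E\,L_t(o_t)+5\,\mathrm{opt}$. We prove by induction that, for step $t$ in round $i$,
$$\mathbb Ev_t\ge\Big(\frac12-0.004\sum_{s<t}s^{-2}\Big)\mathrm{opt}\ge0.49\,\mathrm{opt},\qquad a_t\le5(770\Lambda_i)^{t-1}\mathrm{opt}.\tag{9}$$
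For $t=1$, inequality (4) gives $\mathbb Ev_1\ge\mathbb E\,\Phi_1(x^*/2)\ge\mathrm{opt}/2$, and $a_1=5\,\mathrm{opt}$. Now assume (9) for $t$.

**Energy of the optimum.** For all $x$ we have $2\langle b,x\rangle\le2\,\mathrm{opt}+L(x)/2$. Hence $L_t(x_t)\le4\,\mathrm{opt}-2v_t$, and so $\mathbb E\,L_t(x_t)\le4\,\mathrm{opt}$.

**Sampling error.** Condition on everything before step $t$. For $u\in U_t$, the optimality conditions for $z_t$ and $x_t$ give
$$Z_t(z_t-x_t,u)=L_t(x_t,u)-Z_t(x_t,u)=\sum_{e:\,\operatorname{len}_i(e)>0}\Big(w_e-\frac{\nu_{e,t}}{\alpha_t\operatorname{len}_i(e)}\Big)(\Delta_ex_t)(\Delta_eu).$$
Here we used that $\Delta_eu=0$ when $\operatorname{len}_i(e)=0$. Call this functional $\psi(u)$.

Let $\|\cdot\|_*$ be the Euclidean norm dual to $\sqrt{H_t}$ on $U_t$ modulo constants. Since $Z_t\succeq H_t$, taking $u=z_t-x_t$ gives $Z_t(z_t-x_t)\le\|\psi\|_*^2$.

The bracketed coefficients are independent, with mean 0 and variance $w_e/(\alpha_t\operatorname{len}_i(e))$. By (3), $\|\Delta_e\|_*^2\le\operatorname{len}_i(e)$. So the conditional expectation of $\|\psi\|_*^2$ is at most $L(x_t)/\alpha_t$. Therefore
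$$\mathbb E\,Z_t(z_t-x_t)\le4\,\mathrm{opt}/\alpha_t.$$

**Error of the recursive solves.** For any $x$ determined before step $t$, the conditional expectation of $Z_t(x)$ is at most $L_t(x)$. Thus
$$\mathbb E\,Z_t(z_t-o_t)\le3\,\mathbb E\big[Z_t(z_t-x_t)+Z_t(x_t)+Z_t(o_t)\big]\le3a_t.$$
By (9) and the choice of $\epsilon_t$, it follows that $\mathbb E\,Z_t(y_t-z_t)\le\mathrm{opt}/\alpha_t$. Combining these bounds,
$$\mathbb E\,Z_t(y_t-x_t)\le10\,\mathrm{opt}/\alpha_t,\qquad\mathbb E\,Z_t(y_t-o_t)\le12a_t.\tag{10}$$

**The induction step.** Let $t<T$ and $x'=x_t+F_t(y_t-x_t)$. Then
$$x'-o_{t+1}=(x_t-o_t)-F_t(x_t-o_t)\in U_{t+1},$$
so $x'$ is feasible at step $t+1$. By (4), any rerouting between the two steps does not decrease the expected objective at $x'$. Using (8), (5), $H_t\preceq Z_t$ and (10),
$$\mathbb Ev_{t+1}\ge\mathbb Ev_t-\mathbb E\,L_t\big(F_t(y_t-x_t)\big)\ge\mathbb Ev_t-\frac{320\Lambda_i}{\alpha_t}\mathrm{opt}\ge\mathbb Ev_t-\frac{0.004}{t^2}\mathrm{opt}.$$
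In the same way,
$$\mathbb E\,L_{t+1}(o_{t+1})\le2\,\mathbb E\,L_t(o_t)+2\cdot32\Lambda_i\cdot12a_t,$$
so $a_{t+1}\le770\Lambda_ia_t$. This proves (9).

**The final step.** Condition on everything before step $T$. On $U_T$ we have $\mathbb EZ_T=L_T$. By (3), each sample contributes a form that is at most $L_T/\alpha_T$ on $U_T$. The deterministic part $H_T$ can be split into pieces with the same bound.

Poisson variables are limits of binomial variables, so the matrix Chernoff bound applies. Since $\alpha_T\ge10^5\log2n$, we have $Z_T\succeq L_T/2$ on $U_T$ with probability at least $0.99$.

Let $\mathcal G$ be the event that this holds and no step aborts. Then $\Pr[\mathcal G]\ge0.97$. On $\mathcal G$, equation (8) gives $Q(y_T)\ge v_T-2Z_T(y_T-x_T)$. The returned vector always has $Q\ge0$. Hence
$$\mathbb E\,Q(\text{output})\ge\mathbb Ev_T-0.03\,\mathrm{opt}-20\,\mathrm{opt}/\alpha_T\ge\mathrm{opt}/3.$$

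### 4.5 Implementation in linear work

We cannot afford to inspect every input edge at every step. Instead we build the whole schedule first and then draw all samples together. This does not change the joint law: the schedule ignores the samples, and the sampling rates at step $t$ depend only on the schedule before step $t$.

**Evaluating one length.** For $f\in S_h$ define $\operatorname{len}_h(f)=1/c_f$, and for $i>h$ define
$$\operatorname{len}_i(f)=\sum_{g\in P(f)}\operatorname{len}_i(g).$$
On $S_0=E$ this agrees with the earlier definition. Using Lemma 3(c), precompute $\operatorname{len}_{h+1}(f)$ for all $h<I$ and all $f\in S_h$.

A link with multiplier above $\Lambda_{i-1}$ is not rerouted before round $i$. Therefore, for $f\in S_h$ and $i>h$,
$$\operatorname{len}_i(f)=\operatorname{len}_{h+1}(f)+\sum_{g\in P(f):\ \lambda_g\le\Lambda_{i-1}}\big(\operatorname{len}_i(g)-1/c_g\big).$$
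By Lemma 3(d), the links in this sum can be listed in time $O(i^2)$. The recursion has depth at most $i$. So a single value $\operatorname{len}_i(e)$ takes time $2^{O(i\log2i)}$.

**Drawing all samples.** Let $A_i$ be the sum of $\alpha_t$ over the steps of round $i$, with $A_0=0$. For $h=I,\dots,0$ and $f\in S_h$, use Lemma 3(c) to compute
$$\omega(f)=A_h/c_f+\sum_{g\in P(f)}\omega(g),$$
where the sum is empty for $h=I$. For an input edge this gives $\omega(e)=\sum_t\alpha_t\operatorname{len}_{i(t)}(e)$, where $i(t)$ is the round of step $t$.

Give $e$ a Poisson number of tokens with mean $w_e\omega(e)$. Each token draws a uniform number in $[0,\omega(e)]$. It adds the terms $\alpha_t\operatorname{len}_{i(t)}(e)$ in order until their sum exceeds that number, and takes the last $t$ as its label. By Poisson splitting, the label counts $\nu_{e,t}$ are independent and have the required means.

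A token whose label lies in round $i$ costs $2^{O(i\log2i)}$. The expected number of such tokens is at most $A_is_i$. By (7), the total expected work is $O(m+Y_1)$. Tokens are processed in parallel, each in time $2^{O(I\log2I)}=O(\log 2n)$. A Poisson variable of large mean is generated in parallel as a sum of Poisson variables of mean at most 1.

**Forming the instances.** Step $t$ needs three kinds of values: the cluster sums of $b$, the values $f(o_t)$ on links, and the values $\Delta_eo_t$ on sampled edges.

The cluster sums are updated at each merge. The increment $o_{t+1}-o_t\in U_t$ is stored as one number per cluster, and this suffices to update every $f(o_t)$. At a rerouting, Lemma 3(c) gives the values on the new links. For an end $v$ of a sampled edge, we find its cluster and $o_t(v)$ in time $O(t)$ by following the merges. At the end, $y_T$ is expanded by undoing the merges.

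By (7), all of this, including the residual computations between weak solves, takes work $O(m+n)$. The depth consists of $I$ reroutings with their associated operations from Lemma 3(c), and $I^{O(1)}$ stages of logarithmic depth. This completes the proof of Proposition 4. $\square$

## 5. Reducing the number of vertices

**Lemma 5.** Fix $\theta\in(0,1/6]$. Let $w_1,\dots,w_k>0$, and put
$$D=\sum_jw_j,\qquad\bar x=\frac1D\sum_jw_jx_j,\qquad K(x)=\sum_jw_j(x_j-\bar x)^2.$$
In work $O_\theta(k)$ and depth $O_\theta(\log2k)$ one can build a graph with $O_\theta(k)$ edges whose Laplacian $\tilde K$ satisfies $K\preceq\tilde K\preceq(1+\theta^2)K$.

Such approximations appear in [LPS15]. We include a short proof.

*Proof.* Take a square $N\in[k,4k]$. Use an alias table to write $w/D$ as the average of distributions $\rho_1,\dots,\rho_N$, each supported on at most two indices. Let $P$ be a fixed power of the expander's walk matrix on $N$ points, chosen so that its nontrivial eigenvalues have absolute value at most $\eta=\theta^2/3$. The form
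$$K'(x)=\frac D{2N}\sum_{a,a'}P_{aa'}\,\mathbb E_{j\sim\rho_a,\ j'\sim\rho_{a'}}(x_j-x_{j'})^2$$
is a Laplacian with $O_\theta(k)$ edges.

Shift $x$ so that $\bar x=0$, and let $y_a=\mathbb E_{j\sim\rho_a}x_j$. Then $y\perp\mathbf 1$ and $(D/N)\|y\|^2\le K(x)$. Also $K'(x)=K(x)-(D/N)\,y^TPy$. Hence $|K'(x)-K(x)|\le\eta K(x)$. Take $\tilde K=K'/(1-\eta)$. $\square$

**Lemma 6.** Fix $\theta\in(0,1/6]$. Given an instance with $n$ vertices and $m$ edges, one can compute, in expected work $O_\theta(m)$ and depth $O_\theta(\log2m)$, a number $\beta\ge0$ and an instance with $n'$ vertices and $O_\theta(m)$ edges. Its objective $Q'$ and optimum $\mathrm{opt}'$ satisfy:

(a) $\mathbb E[n'-1]\le(1-\theta/2)(n-1)$;

(b) every vector $x'$ extends, within the same cost, to a vector $x$ with $Q(x)\ge\beta+Q'(x')$;

(c) $\mathbb E[\beta+\mathrm{opt}']\ge\mathrm{opt}/(1+30\theta^2)$.

*Proof.* Delete loops. If $n=1$ there is nothing to do. Otherwise, mark each vertex independently with probability $\theta$. Let $J$ be the set of marked vertices that send at least half of their weighted degree to unmarked vertices. By Markov's inequality,
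$$\Pr[v\in J]\ge\theta(1-2\theta)\ge\theta/2.$$
We eliminate $J$, which gives (a).

First we make $J$ independent. For each edge $uv$ inside $J$, choose an edge $vz$ from $v$ to an unmarked vertex, with probability proportional to its weight. Replace $uv$ by two new edges $uz$ and $zv$, each of weight $2w_{uv}$. The resulting Laplacian $L_1$ always satisfies $L_1\succeq L$.

The two new edges have total energy at most $w_{uv}\big(4(x_u-x_v)^2+6(x_v-x_z)^2\big)$. An edge is replaced with probability at most $\theta^2$. Given the marks, the edge $vz$ is chosen with probability at most $2w_{vz}/d_v$, where $d_v$ is the weighted degree of $v$. Summing over all edges,
$$\mathbb E\,L_1(x)\le(1+4\theta^2+24\theta^2)\,L(x).$$

In $L_1$, the star at $u\in J$ has energy $D_u(x_u-\bar x_u)^2+K_u(x)$. Here $D_u$, $\bar x_u$ and $K_u$ are defined as in Lemma 5 from the edges at $u$. Replace each $K_u$ by $\tilde K_u$. This gives a form
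$$L_2(x)=L'(x|_{V\setminus J})+\sum_{u\in J}D_u(x_u-\bar x_u)^2,$$
where $L'$ is a Laplacian with $O_\theta(m)$ edges. Always $L_2\succeq L$, so the graph of $L'$ is connected. Moreover,
$$\mathbb EL_2\preceq(1+\theta^2)(1+28\theta^2)L\preceq(1+30\theta^2)L.$$

Given $x'$ on $V\setminus J$, the function $2\langle b,x\rangle-L_2(x)$ is maximized by setting $x_u=\bar x_u+b_u/D_u$ for $u\in J$. Its value there is
$$\beta+2\langle b',x'\rangle-L'(x'),\qquad\beta=\sum_{u\in J}b_u^2/D_u.$$
Here $b'\perp\mathbf 1$ is obtained by distributing each $b_u$ to the neighbours of $u$ in proportion to the weights. The new instance is $(L',b')$.

Part (b) follows from $L_2\succeq L$. Part (c) follows by evaluating $2\langle b,x\rangle-L_2(x)$ at $x^*/(1+30\theta^2)$. $\square$

## 6. Proof of Theorem 1

**One level of recursion.** Put $\gamma=\delta/9$ and $\theta=\gamma/240$. Let $h$ be a large constant, chosen below, and put $\rho=e^{-30\theta^2h}$.

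Given an instance with $m$ edges, where $m$ exceeds a sufficiently large constant, apply Lemma 6 $h$ times. The result has at most $B^hm$ edges, where $B$ depends only on $\theta$. If it has more than
$$\bar n=4e^{-\theta h/2}m/\rho$$
vertices, return 0. By Lemma 6(a) and Markov's inequality, this happens with probability at most $\rho/2$. Otherwise apply Proposition 4 and extend its output back using Lemma 6(b).

Let $X$ be the sum of the $h$ numbers $\beta$ and the optimum of the last instance. Lemma 6 gives $0\le X\le\mathrm{opt}$ and $\mathbb EX\ge\rho\cdot\mathrm{opt}$. So this procedure has progress at least $\frac13(\rho-\rho/2)=\rho/6$. By (1), repeating it $\lceil6/\rho\rceil$ times gives a weak solver.

In Proposition 4 we have $r=\log(2+B^hm/\bar n)=O_\gamma(h)$. So for each $i$ there are $O(i^7/\rho)$ recursive calls, each with
$$O_\gamma\big(2^{-i}h^4e^{-\theta h/2}m/\rho\big)$$
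edges. Let $m_c$ be the number of edges in call $c$. Since $60\theta^2=\gamma\theta/4$,
$$\sum_c(m_c/m)^\gamma=O_\gamma\big(h^4e^{-\gamma\theta h/2}\rho^{-2}\big)=O_\gamma\big(h^4e^{-\gamma\theta h/4}\big).$$
Fix $h$ so that this is at most $1/2$. Then every $m_c<m$, and we always have
$$\sum_cm_c^\gamma\le m^\gamma/2,\qquad\sum_cm_c\le m/2.\tag{11}$$
Apart from the recursive calls, the expected work is $O_\gamma(m)$ and the expected depth is $\log^2m\,(\log\log m)^{O(1)}$. There are $(\log\log m)^{O(1)}$ calls.

Recursing down to constant size and solving exactly there already gives a weak solver with expected work $O(m)$.

**Depth.** Let $m$ now be the size of the original instance, and stop the recursion at instances with at most $m_0=m/\log^8m$ edges. We may assume that $m$ is large.

At a leaf, run the base solver with relative error $1/4$. Return 0 if it exceeds its resource bounds or its output has $Q<0$. Leaves with $O(1)$ vertices are solved exactly. This is a weak solver.

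By (11), over the whole recursion tree we have $\sum_cm_c\le2m$ and $\sum_cm_c^\gamma\le2m^\gamma$. The internal calls therefore take expected work $O(m)$. The leaves have total size at most
$$2m^\gamma m_0^{1-\gamma}\le2m/\log^4m,$$
so they also take work $O(m)$.

There are at most $2(m/m_0)^\gamma=2\log^{8\gamma}m$ internal calls, each with $(\log\log m)^{O(1)}$ children. Running all calls one after another gives expected depth
$$\log^{2+8\gamma}m\,(\log\log m)^{O(1)}=O(\log^{2+\delta}m).$$
By (1), $O(\log(1/\epsilon))$ repetitions prove the theorem for Laplacians of connected graphs.

**General SDD matrices.** For a disconnected Laplacian, choose one vertex in each component and identify the chosen vertices. Since $b$ sums to zero on each component, this gives an equivalent connected instance.

For an SDD matrix $M$ we use Gremban's reduction [Gre96]. Take two vertices $i^+,i^-$ for each index $i$, and add edges as follows.

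- For $i<j$ with $M_{ij}<0$, add $i^+j^+$ and $i^-j^-$, each of weight $|M_{ij}|$.
- For $i<j$ with $M_{ij}>0$, add $i^+j^-$ and $i^-j^+$, each of weight $M_{ij}$.
- Add $i^+i^-$ with weight $\frac12\big(M_{ii}-\sum_{j\ne i}|M_{ij}|\big)$, if this is positive.

The Laplacian of this graph maps $(x,-x)$ to $(Mx,-Mx)$. Vectors of the forms $(x,x)$ and $(x',-x')$ are orthogonal with respect to it. Solve the Laplacian system with right-hand side $(b,-b)$, obtaining $(y^+,y^-)$, and return $(y^+-y^-)/2$. This does not increase the relative error. The graph has $O(m)$ edges, and $\log m=O(\log n)$. $\square$
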